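\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fix}{\operatorname{Fix}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Arnoux--Yoccoz maps and toral automorphisms]
{The Arnoux--Yoccoz diffeomorphism inside a toral automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Arnoux--Yoccoz diffeomorphism of genus $3$ is topologically conjugate to the restriction of a hyperbolic automorphism of the $6$-torus to an invariant closed surface. The Arnoux--Yoccoz diffeomorphisms of higher genus embed in no hyperbolic toral automorphism.

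The cube of the genus $3$ map belongs to a semigroup on three generators, and we determine exactly which words in all three generators embed.

It follows that the Arnoux--Yoccoz flat surface is a counterexample to the L-cut conjecture of Bouwman and Kwapisz, and that the associated pseudo-Anosov map of genus $2$ embeds in an automorphism of the $4$-torus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The pseudo-Anosov diffeomorphisms $\Phi_g$, $g\geq 3$, of Arnoux and Yoccoz~\cite{AY} have long served to test which properties of translation surfaces of genus $2$ survive in higher genus. The map $\Phi_g$ is affine on a translation surface of genus $g$ with two zeroes of order $g-1$. It stretches by the Pisot root of the irreducible polynomial
$$P_g(t)=t^g-t^{g-1}-\dots-t-1 .$$
Write $\Phi=\Phi_3$, and let $(X,\omega)$ be its surface. Hubert, Lanneau and M\"oller~\cite{HLM} showed that the Veech group of $(X,\omega)$ is non-elementary, while its Teichm\"uller disc is dense in the hyperelliptic locus of $\mathcal H^{\rm odd}(2,2)$. Earlier, Arnoux~\cite{Ar} had found that a space-filling curve semiconjugates the underlying interval exchange to a translation of $\T^2$.

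We exhibit a further difference between genus $2$ and genus $3$, which concerns how much of the dynamics can be read from homology. We do not address the question that motivated \cite{HLM}, whether some Veech group is generated by one hyperbolic element.

Say that a homeomorphism $f$ of a closed surface $S$ \emph{embeds} if there are a hyperbolic automorphism $B$ of a torus $\T^N$ and a continuous injection $e:S\to\T^N$ with $e\circ f=B\circ e$. Smale asked whether a hyperbolic toral automorphism can preserve a compact manifold other than a finite union of tori (see \cite{Hi,Ba}). It cannot if the submanifold is $C^1$ (see \cite{Ma}). Pseudo-Anosov maps that act hyperbolically on homology are the natural candidates for topological examples, because the \emph{Franks map} $h:S\to H_1(S;\R)/H_1(S;\Z)$ semiconjugates them to their linear action \cite{Fr}. Such a map embeds if and only if $h$ is injective.

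For orientable foliations, Fathi~\cite{Fa} proved that $h$ is locally injective away from the singularities, and Barge and Kwapisz~\cite{BaK} proved that it is injective almost everywhere. Band~\cite{Ba} found a class of maps for which $h$ is not injective. Bouwman and Kwapisz~\cite{BoK} proved that it is never injective in genus $2$ when the foliations are orientable. We settle the question for the Arnoux--Yoccoz family.

\begin{Theorem}\label{thm:AY}
The diffeomorphism $\Phi_g$ embeds if and only if $g=3$. In particular, an automorphism of $\T^6$ with characteristic polynomial $(t^3-t^2-t-1)(t^3+t^2+t-1)$ preserves a topologically embedded closed surface of genus $3$, on which it is conjugate to $\Phi$.
\end{Theorem}

By work of Liechti and Strenner~\cite{LS}, the cube of $\Phi$ is a product of Dehn twists along a closed chain of six curves. Number these curves cyclically. Let $\tau_j$ be the twist along the $j$-th curve, positive for even $j$ and negative for odd $j$, and put
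$$R_j=\tau_j\tau_{j+3},\qquad j\in\Z/3 .$$
Then $\Phi^3$ is given by the word $R_0R_1R_2$. Every positive word containing the three letters defines a pseudo-Anosov class with orientable foliations. The letters act on a rank $3$ sublattice of the homology by the matrices of Arnoux and Rauzy~\cite{AR}.

\begin{Theorem}\label{thm:words}
Let $\phi$ be the pseudo-Anosov map defined by a positive word containing $R_0$, $R_1$ and $R_2$. Then $\phi$ embeds if and only if any two of the three letters are neighbours somewhere in the word, read cyclically.
\end{Theorem}

Thus $R_0^kR_1^lR_2^m$ embeds for all $k,l,m\geq1$, whereas $R_1R_0R_2R_0$ does not. The same method gives maps that embed in every genus $g\geq 2$ (Theorem~\ref{thm:main}).

The obstruction found in \cite{BoK} is geometric. An \emph{L-cut} on a translation surface is a path made of a vertical segment followed by a horizontal one, with no zero except possibly at its ends. Two distinct L-cuts are \emph{parallel} if they have the same endpoints and together form a null-homologous loop. Bouwman and Kwapisz constructed parallel L-cuts in genus $2$ and conjectured that they exist in every genus $g>1$.

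\begin{Corollary}\label{cor:Lcut}
The Arnoux--Yoccoz surface $(X,\omega)$ has no pair of parallel L-cuts.
\end{Corollary}

\begin{proof}
Parallel L-cuts lift to the universal abelian cover with common endpoints. Their corners lie on unstable segments leaving one endpoint and on stable segments arriving at the other. So the images of the corners under the lifted Franks map differ by a vector that is both stable and unstable, hence zero. By Theorem~\ref{thm:AY} the corners coincide. They are regular points and the two L-cuts have the same holonomy, so the L-cuts coincide.
\end{proof}

The quotient of $(X,\omega)$ by its hyperelliptic involution is a sphere carrying a quadratic differential with six simple poles. The double cover branched at the poles is the genus $2$ surface $(Y,\tilde q)$ whose Teichm\"uller disc is shown in \cite{HLM} to be dense in the moduli space of quadratic differentials. This surface also shows that the theorem of \cite{BoK} needs its orientability hypothesis.

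\begin{Corollary}\label{cor:genus2}
The pseudo-Anosov maps induced by $\Phi$ on $(Y,\tilde q)$ embed in hyperbolic automorphisms of $\T^4$.
\end{Corollary}

Two points have the same image under the lifted Franks map only if their orbits stay at bounded distance in the abelian cover. We tile this cover by squares and replace each point by the centre of its square, which is a Weierstrass point. In homology these centres lie on straight lines along the twisting curves. As a result, a certain quadratic form in the difference of two centres never decreases. It takes discrete values, so it is eventually constant on a bounded pair, and we classify the motions that keep it constant.

Monotone quadratic forms are a classical tool for proving expansiveness, going back to Lewowicz. On homology our form is of the kind used by Shin and Strenner~\cite{SS} for Penner's construction, and our piecewise linear maps are linked twist maps. What makes the argument work is that monotonicity survives, with no error term, for the nonlinear motion of the centres.

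\section{Background}

\subsection{The Franks map}
Let $f$ be a homeomorphism of a closed orientable surface $S$. Put $L=H_1(S;\Z)$ and $H=H_1(S;\R)$, and suppose that $A=f_*$ is hyperbolic. Let $\hat f$ be a lift of $f$ to the universal abelian cover $\hat S$. By \cite{Fr} (see also \cite{Bo}) there is a unique continuous $L$-equivariant map $\hat h:\hat S\to H$ with $\hat h\circ\hat f=A\circ\hat h$. It descends to the Franks map $h:S\to H/L$, which is injective if and only if $\hat h$ is.

\begin{Lemma}\label{lem:universal}
If $e:S\to\T^N$ is continuous, $B$ is a hyperbolic automorphism and $e\circ f=B\circ e$, then $e=e_*\circ h$ up to a translation.
\end{Lemma}

\begin{proof}
Lift $e$ to $\hat e:\hat S\to\R^N$. The map $u=\hat e-e_*\circ\hat h$ is $L$-periodic, hence bounded, and $u\circ\hat f=Bu+m$ for a constant $m$. The only bounded orbit of $y\mapsto By+m$ is its fixed point, so $u$ is constant.
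\end{proof}

Hence $f$ embeds if and only if $h$ is injective. Since $h$ is also a Franks map for every power of $f$, this property is unchanged by taking powers.

\subsection{Pseudo-Anosov maps}\label{sec:pA}
We use three standard facts.

\begin{itemize}
\item[(E)] An expansive homeomorphism of a closed orientable surface of genus at least $2$ is topologically conjugate to a pseudo-Anosov map \cite{Hd,Le}, and isotopic pseudo-Anosov maps are conjugate \cite[Expos\'e 12]{FLP}. Hyperbolic toral automorphisms are expansive. So a homeomorphism that embeds is conjugate to the pseudo-Anosov map in its isotopy class.

\item[(P)] Suppose that two multicurves fill $S$ and that each complementary disc has at least six sides. Mark a point in each disc. Consider a product of positive twists along curves of the first multicurve and negative twists along curves of the second, in which every curve occurs. It is isotopic, relative to the marked points, to a pseudo-Anosov map whose singularities are the marked points \cite{Pe}.

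\item[(I)] Let $x$ be a fixed point of an orientation preserving pseudo-Anosov map, with $k$ unstable prongs ($k=2$ if $x$ is regular). Its index is $1-k$ if each prong is preserved, and $1$ otherwise.
\end{itemize}

\section{Closed chains of cylinders}

\subsection{The surfaces}
Fix an even integer $n\geq4$ and a sign $\varepsilon$. Let $V$ be the $n$-dimensional space of real sequences $(x_j)_{j\in\Z}$ with $x_{j+n}=\varepsilon x_j$. Let $e_j\in V$ have $j$-th term $1$ and vanish at the indices not congruent to $j$ modulo $n$. Put
$$a_j=e_{j-1}+e_{j+1},\qquad s_j(x)=x_{j-1}+x_{j+1}.$$
When only the coordinate axis matters, indices are taken modulo $n$.

A \emph{square with indices $j,j+1$} is a set $m+[0,1]e_j+[0,1]e_{j+1}$ with $m$ integral. If $c$ is its centre, its indices are those $i$ for which $c_i\notin\Z$. The square is the product of the intervals $I_i=[\lfloor c_i\rfloor,\lceil c_i\rceil]$. We consider the following unions of squares, each invariant under a lattice $L$.

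\begin{itemize}
\item[$\hat M_g$:] Here $n=2g$ and $\varepsilon=(-1)^{g+1}$. Take all squares with $m_1+\dots+m_n\equiv j \pmod 2$. The lattice $L$ consists of the integral vectors with even coordinate sum.
\item[$\hat M'$:] Here $n=6$ and $\varepsilon=-1$. Take all squares at whose centre the forms $x_0-x_2+x_4$ and $x_1-x_3+x_5$ both equal $\frac12$. The lattice $L$ consists of the integral vectors on which both forms vanish.
\end{itemize}

Let $\hat S$ be one of these, $S=\hat S/L$ and $H=L\otimes\R$. The vectors $a_j$ lie in $L$ and span $H$. For $\hat M_g$ this holds because a relation $\sum_{j=1}^n t_ja_j=0$ with $t\in V$ gives $t_{j+2}=-t_j$, hence $t_{j+n}=-\varepsilon t_j$ and $t=0$.

If a square of $\hat S$ has centre $c$ and index $i$, then all the points $c+\frac k2a_i$, $k\in\Z$, are centres of squares of $\hat S$. These squares form a \emph{strip of index $i$}. It is the product of $I_i$ with a staircase in the coordinates $x_{i-1},x_{i+1}$. The pair $(x_i,s_i)$ identifies the strip with $I_i\times\R$, and on it both $x_{i-1}$ and $x_{i+1}$ are nondecreasing functions of $s_i$.

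Let $v$ be a vertex of a square of $\hat S$, and write this square as $v+[0,1]u_j+[0,1]u_{j+1}$ with $u_l=\epsilon_le_l$ and $\epsilon_l=\pm1$. Extend the signs by $\epsilon_{l+2}=-\epsilon_l$, and put
$$\kappa_l=v+[0,1]u_l+[0,1]u_{l+1}.$$
Then
\begin{equation}\label{eq:link}
\operatorname{centre}(\kappa_l)-\operatorname{centre}(\kappa_{l-1})=\tfrac12\epsilon_{l+1}a_l ,
\end{equation}
so every $\kappa_l$ belongs to $\hat S$. We call $\sigma_l=\epsilon_l\epsilon_{l+1}$ the \emph{sign} of $\kappa_l$ at $v$. Signs alternate around $v$.

\begin{Lemma}
The quotients $M_g$ and $M'$ are closed orientable surfaces of genus $g$ and $2$ respectively, and $\hat S$ is the universal abelian cover of $S$.
\end{Lemma}

\begin{proof}
We have $u_{l+n}=-u_l$ in $\hat M_g$ and $u_{l+n}=u_l$ in $\hat M'$. So the $\kappa_l$ form a cycle of $2n$, respectively $n$, distinct squares. For each pair of indices the definitions allow exactly two, respectively one, square at $v$. Hence there are no other squares at $v$, and $\hat S$ is a surface. The forms $(-1)^i\,dx_i\wedge ds_i$ on the strips define an $L$-invariant orientation.

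The $1$-skeleton of $\hat M_g$ is the whole cubical grid, and that of $\hat M'$ is a product of two honeycomb graphs. So $\hat S$ is connected, and $H_1(S;\Z)$ maps onto $L$. The quotient $S$ has $n$ squares, $2n$ edges, and two, respectively four, vertices. This gives the genus, and $H_1(S;\Z)=L$ follows by comparing ranks.
\end{proof}

\subsection{The twists}
Define a homeomorphism $\tau_i$ of $\hat S$ as follows. It preserves each strip of index $i$ and acts there by
$$(x_i,s_i)\mapsto(x_i,\,s_i+2x_i).$$
At all points with $x_i\in\Z$ it is given by $x\mapsto x+x_ia_i$. The two rules agree on the boundary of a strip. The map $\tau_i$ changes only the coordinates $i\pm1$, and it increases their sum by $2x_i$.

For $m\in L$ we have $\tau_i(x+m)=\tau_i(x)+A_im$, where $A_im=m+m_ia_i$. The strips of index $i$ project to one cylinder in $S$, made of two squares. The map $\tau_i$ descends to a Dehn twist in this cylinder, whose handedness depends on the parity of $i$. The core curves form a closed chain.

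A \emph{word} $i_0\dots i_{\ell-1}$ defines the map $\hat f=\tau_{i_{\ell-1}}\circ\dots\circ\tau_{i_0}$, its quotient $f$ on $S$, and the linear map $A=A_{i_{\ell-1}}\cdots A_{i_0}$ of $H$. We always assume that every index occurs, and we extend the word periodically to $(i_k)_{k\in\Z}$. For $n=6$ the letter $R_j$ stands for the two commuting twists $\tau_j$ and $\tau_{j+3}$.

\subsection{A quadratic form}
Write $x\in H$ as $\sum_{j=1}^nt_ja_j$ with $t\in V$, so that $x_j=t_{j-1}+t_{j+1}$. Set
$$Q(x)=\sum_{j=1}^n t_jt_{j+1}=\frac12\sum_{j=1}^nt_jx_j .$$
This does not depend on the choice of $t$, because the map $t\mapsto x$ is symmetric. We have
\begin{equation}\label{eq:Q}
Q(x+\theta a_i)=Q(x)+\theta x_i\qquad(\theta\in\R).
\end{equation}
In particular $Q(a_i)=0$ and $Q(A_ix)=Q(x)+x_i^2$. Since every index occurs, $Q\circ A-Q$ is positive definite. If $x+\sqrt{-1}\,y$ were an eigenvector of $A$ with eigenvalue of modulus $1$, we would have $Q(Ax)+Q(Ay)=Q(x)+Q(y)$. So \emph{$A$ is hyperbolic}.

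\begin{Lemma}\label{lem:signs}
Let $D$ be the difference of the centres of two distinct squares at a vertex. If the squares have opposite signs, then $Q(D)=0$. Otherwise $Q(D)$ has their common sign.
\end{Lemma}

\begin{proof}
We may take the squares to be $\kappa_j$ and $\kappa_{j+r}$ with $0<r\leq n$, where $r=n$ occurs only in $\hat M_g$. By \eqref{eq:link}, $2D=\pm\sum_{l=j+1}^{j+r}\epsilon_{l+1}a_l$. For $r<n$ we get $4Q(D)=\sigma_{j+2}+\dots+\sigma_{j+r}$, which is $0$ for odd $r$ and $\sigma_j$ for even $r$. For $r=n$ there is one more term, namely $\varepsilon\,\epsilon_{j+n+1}\epsilon_{j+2}=-\sigma_{j+1}=\sigma_j$.
\end{proof}

\section{Pairs of orbits}

This section proves the following criterion.

\begin{Theorem}\label{thm:main}
Let $S$ be $M_g$ or $M'$. Suppose that the periodic word satisfies one of these conditions.
\begin{itemize}
\item[(a)] We have $n=6$, the word is a word in $R_0,R_1,R_2$, and any two of these letters are neighbours somewhere.
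\item[(b)] A subword whose letters are exactly the even indices is immediately followed by a subword whose letters are exactly the odd indices.
\end{itemize}
Then the Franks map of $f$ is injective. Consequently $f$ is conjugate to the pseudo-Anosov map in its isotopy class, and this map embeds.
\end{Theorem}

Either condition implies:
\begin{equation}\label{eq:star}
\text{for each $j$, the indices $j-1$ and $j+1$ occur somewhere with no $j$ between them.}
\end{equation}

\subsection{Itineraries}
An \emph{orbit} is a sequence in $\hat S$ with $p^{k+1}=\tau_{i_k}(p^k)$ for $k\in\Z$. An \emph{itinerary} for it is a sequence of squares of $\hat S$ containing the points $p^k$, whose centres satisfy
\begin{equation}\label{eq:itinerary}
c^{k+1}=c^k+\theta_k\,a_{i_k},\qquad \theta_k\in\tfrac12\Z\cap I^k_{i_k}.
\end{equation}
Every orbit has an itinerary. Indeed, let $i=i_k$. If $c^k_i\in\Z$, take the image of the $k$-th square. If $I_i^k=[m,m+1]$, the point slides along its strip by an amount in $[2m,2m+2]$, so it lands in a square with $2\theta_k\in\{2m,2m+1,2m+2\}$. The same construction works backwards in time.

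Fix two orbits $p^k,p'^k$ with itineraries, and put
$$\delta^k=p'^k-p^k,\qquad D^k=c'^k-c^k\in H .$$
We drop $k$ when the time is understood. An index $j$ \emph{separates} if $I_j\cap I_j'=\emptyset$. The two squares meet if and only if no index separates. A step with $i_k=i$ is a \emph{tie at $i$} if $c_i=c_i'\notin\Z$. It is a \emph{translation} if $\theta_k=\theta_k'$ is an integer and $I_i\cap I'_i=\{\theta_k\}$. A translation moves both squares by the same element of $L$. We call ties and translations \emph{neutral} steps. The index of a neutral step does not separate, either before or after the step.

\begin{Lemma}\label{lem:monotone}
We have $Q(D^{k+1})\geq Q(D^k)$, with equality if and only if the step is neutral.
\end{Lemma}

\begin{proof}
Let $i=i_k$. By \eqref{eq:Q} the increase is $(\theta_k'-\theta_k)D_i$. If $D_i=0$, the step is a tie or a translation. If $D_i>0$, then $\lceil c_i\rceil\leq\lfloor c_i'\rfloor$, because $c_i$ and $c_i'$ are distinct elements of $\frac12\Z$. So $\theta_k\leq\theta'_k$, with equality exactly for a translation. The case $D_i<0$ is symmetric.
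\end{proof}

\subsection{Neutral steps}
Call the two squares \emph{aligned} if they lie in a common strip, and \emph{cornered} if they meet in exactly one point. Squares that meet are aligned or cornered. If they are aligned in a strip of index $j$, then $D$ is a multiple of $a_j$, and so $Q(D)=0$.

\begin{Lemma}\label{lem:dichotomy}
Assume (a) or (b), and suppose that all steps in an infinite interval of time are neutral. Then the squares are aligned throughout this interval, or cornered throughout it.
\end{Lemma}

\begin{proof}
We first show that neutral steps preserve each property, in both directions of time. This is clear for translations. A tie at $i$ cannot start or end with cornered squares, since their intersection would contain a segment parallel to $e_i$. Suppose that it starts or ends with squares in a strip of index $j$. If $j=i$, they lie in that strip at both times. Otherwise $j=i\pm1$, and $D_i=0$ forces $D=0$, so the squares lie in a common strip of index $i$ as well.

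Now suppose, for a contradiction, that the squares are never aligned or cornered. Then they never meet.

In case (b), the even coordinates of the centres are constant during the even subword, and each even index occurs there. So no even index separates at its end. Likewise no odd index separates at the start of the odd subword. The squares therefore meet at that moment.

In case (a), cut the word into maximal runs of one letter. During a run of $R_i$ the coordinates $i$ and $i+3$ of both centres are constant. So neither of these indices separates, and ties can occur at only one of them. Call the run a \emph{passage} if the runs before and after it have different letters. Then each of the six indices fails to separate at one end of the passage at least. As the squares never meet, the passage cannot consist of translations only. It contains a tie, say at $i$.

Throughout this passage both squares have index $i$, and only the coordinates $i\pm1$ of $D$ vary. Neither square has $i+2$, $i+3$ or $i+4$ as an index, and each of these fails to separate at some moment. Hence during the passage
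\begin{equation}\label{eq:passage}
D_i=D_{i+2}=D_{i+3}=D_{i+4}=0,\qquad D_{i+1}\neq D_{i-1}.
\end{equation}
The inequality holds because the squares are not aligned.

Passages exist, since all three letters occur. They do not all have the same letter $R_i$: the other two letters are neighbours somewhere, and the run just before the next $R_i$ is a passage. So there are two consecutive passages with different letters. Let the first have its ties at $i$, and let the second have letter $R_{i+1}$; the case of $R_{i-1}$ is symmetric.

From the first passage to the second, only $R_i$ and $R_{i+1}$ occur. Successive ties are at equal or adjacent indices, since between them the squares are only translated. Neither $i+3$ nor $i+4$ is adjacent to $i$ or $i+1$. So all ties in this stretch are at $i$ or $i+1$, and none of them changes $D_{i+1}-D_{i-1}$. By \eqref{eq:passage} this difference is nonzero in the first passage. By \eqref{eq:passage} with $i+1$ in place of $i$, both $D_{i+1}$ and $D_{i-1}=\pm D_{i+5}$ vanish in the second. This is a contradiction.
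\end{proof}

\begin{Lemma}\label{lem:corner}
Suppose that the steps are neutral and the squares are cornered in an interval of time. Let $v^k$ be their common vertex, and let $j,j+1$ be the indices of the first square. Then over one period $z=p-v$ is multiplied by a hyperbolic matrix. Moreover $z=0$ in each of two cases: the first square is positive at $v$ and the interval is unbounded above, or it is negative at $v$ and the interval is unbounded below.
\end{Lemma}

\begin{proof}
Every step is a translation by $v_ia_i$, so $v^k$ is an orbit and $z^k$ stays in a fixed square $[0,1]u_j+[0,1]u_{j+1}$. The step $j$ adds $2z_j$ to $z_{j+1}$, and the step $j+1$ adds $2z_{j+1}$ to $z_j$. Other steps leave $z$ unchanged. The matrix of a period therefore has determinant $1$ and positive entries. A nonzero $z$ with $z_jz_{j+1}\geq0$ is unbounded in forward time, and one with $z_jz_{j+1}\leq0$ is unbounded in backward time.
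\end{proof}

\begin{Lemma}\label{lem:aligned}
Assume \eqref{eq:star}. If $\delta^k$ is bounded, all steps are neutral and the squares are always aligned, then $\delta^k=0$.
\end{Lemma}

\begin{proof}
Put $P(\delta)=\sum_{l=1}^n\delta_l\delta_{l+1}$. If the squares lie in a strip of index $j$, then $\delta$ vanishes outside the indices $j-1,j,j+1$. Also $\delta_{j-1}\delta_{j+1}\geq0$ and $P(\delta)=\delta_j(\delta_{j-1}+\delta_{j+1})$.

Consider a step $i$, and call $\delta_i$ its \emph{amplitude}. If the step is a tie, we may take $j=i$, and $P$ increases by $2\delta_i^2$. Otherwise the squares lie in a strip of index $j\neq i$ both before and after the step. If $i=j\pm1$, the only change in $\delta$ is that $\delta_j$ increases by $2\delta_i$, and $P$ increases by at least $2\delta_i^2$. For any other $i$ we have $p_i=p_i'\in\Z$, and $\delta$ does not change. So $P$ always increases by at least twice the square of the amplitude.

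We claim that if all amplitudes vanish during two periods, then $\delta=0$. In that case only ties can change $\delta$. If two successive ties are at different indices, these are adjacent, and the aligned squares coincide between the two ties. Both coordinates of $\delta$ in that square are amplitudes, so $\delta=0$. Otherwise there is an index $j$ such that $\delta$ changes only at steps $j$, and only in the coordinates $j\pm1$. The other coordinates are amplitudes at some time, so they vanish. By \eqref{eq:star}, there is a time at which $\delta_{j-1}$ and $\delta_{j+1}$ both vanish. This proves the claim.

Since $P(\delta^k)$ is bounded, the amplitudes tend to $0$ as $k\to\pm\infty$. Modulo simultaneous translation by $L$, the pairs of points range in a compact set and the pairs of squares in a finite set. Take a limit along multiples of the period, in either direction of time. The claim applies to the limit, so $P(\delta^k)\to0$ in both directions. By monotonicity $P(\delta^k)$ is identically zero. Then all amplitudes vanish, and the claim finishes the proof.
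\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Suppose that $\hat h(p)=\hat h(p')$ with $p\neq p'$. The map $x\mapsto\hat h(x)-x$ is $L$-periodic, hence bounded. So the orbits of $p$ and $p'$ stay at bounded distance, and $D^k$ takes finitely many values. By Lemma~\ref{lem:monotone}, $Q(D^k)$ has a constant value $Q_+$ for $k$ near $+\infty$ and a constant value $Q_-\leq Q_+$ for $k$ near $-\infty$. All steps in these two ranges are neutral.

If $Q_+>0$, the squares are cornered for large $k$ by Lemma~\ref{lem:dichotomy}, and both are positive by Lemma~\ref{lem:signs}. Lemma~\ref{lem:corner} then gives $p^k=v^k=p'^k$, which is false. So $Q_+\leq0$. In the same way $Q_-\geq0$.

Hence $Q(D^k)=0$ for all $k$, and every step is neutral. By Lemma~\ref{lem:dichotomy} the squares are always cornered or always aligned. Lemma~\ref{lem:corner} or Lemma~\ref{lem:aligned} now gives $p=p'$. So $\hat h$ is injective. The last assertion of the theorem follows from~(E). \qed

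\section{Application to the Arnoux--Yoccoz diffeomorphisms}

\subsection{Proof of Theorem~\ref{thm:AY} in genus 3}\label{sec:g3}
Liechti and Strenner prove the following \cite[Theorems 1.1 and 1.2, and the proof of Proposition 2.3]{LS}. The surface $X$ is the orientation cover of a nonorientable surface filled by three two-sided simple closed curves, any two of which meet exactly once. The $k$-th curve lifts to two disjoint curves $\alpha_k,\beta_k$. The $\alpha_k$ are pairwise disjoint, and so are the $\beta_k$. Up to conjugacy and inversion, the class of $\Phi^3$ is
$$T_{\alpha_2}T_{\beta_2}^{-1}\circ T_{\alpha_1}T_{\beta_1}^{-1}\circ T_{\alpha_0}T_{\beta_0}^{-1}.$$

It follows that $\alpha_k$ meets $\beta_l$ exactly once for $k\neq l$. So $\alpha_0,\beta_1,\alpha_2,\beta_0,\alpha_1,\beta_2$ is a closed chain that fills $X$. Each curve has only two intersection points, so a neighbourhood of the chain is determined by the signs of the intersections. We can prescribe five of the six signs by orienting the curves. The two choices for the last sign give the chains of core curves in $M_3$ and $M'$.

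Since $X$ has genus $3$, it is $M_3$, and $\Phi^3$ or its inverse is isotopic to the map $f$ of the word $R_0R_1R_2$. This word satisfies condition (a). By Theorem~\ref{thm:main}, $\Phi^3$ embeds, and therefore so does $\Phi$.

\subsection{Proof of Theorem~\ref{thm:AY} in higher genus}\label{sec:high}
Let $g\geq3$ and $A=(\Phi_g)_*$. The derivative of $\Phi_g$ has positive eigenvalues $\lambda^{\pm1}$, and these are eigenvalues of $A$. So the characteristic polynomial of $A$ is the product of the distinct irreducible polynomials $P_g$ and $t^g+t^{g-1}+\dots+t-1$. As $\lambda$ is a Pisot number, $A$ is hyperbolic.

If $\zeta^g=1$ and $\zeta\neq1$, then $P_g(\zeta)=1$. Hence $I+A+\dots+A^{g-1}$ has determinant $\pm1$, and $A^g$ has the same fixed points on the torus as $A$. Thus
\begin{equation}\label{eq:fix}
\Phi_g \text{ embeds}\quad\Longrightarrow\quad\Fix(\Phi_g^g)=\Fix(\Phi_g).
\end{equation}

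Newton's identities give $\operatorname{tr}A=1-1=0$ and $\operatorname{tr}A^g=(2^g-1)+(2g-1)$. By (I), a regular fixed point of a power of $\Phi_g$ has index $-1$, and a fixed zero has index $1$ or $1-2g$. The Lefschetz number of $\Phi_g$ is $2$, so $\Phi_g$ has no regular fixed point. The Lefschetz number of $\Phi_g^g$ is $4-2g-2^g$, so $\Phi_g^g$ has at least $2^g-2g-2$ regular fixed points. This number is positive for $g\geq4$, and then \eqref{eq:fix} shows that $\Phi_g$ does not embed. \qed

\subsection{Proof of Corollary~\ref{cor:genus2}}
Let $c$ be the centre of a square. On both $M_3$ and $M'$, the map $x\mapsto 2c-x$ induces an involution $\iota$ that turns each square by $\pi$. It commutes with the twists and acts by $-1$ on homology. It fixes the six centres, and in $M_3$ it also fixes the two vertices. The gluings of the six squares in $M_3$ and $M'$ differ only by a half-turn. So $M_3/\iota=M'/\iota$, and the twists induce the same maps on this sphere.

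By \S\ref{sec:g3} and (E) we may identify $X$ with $M_3$ so that $\Phi^{\pm3}=f$. Let $\vartheta$ be the product of $\iota$ with the hyperelliptic involution of $X$. It commutes with $f$ and acts trivially on homology, so it has a fixed point. By Lemma~\ref{lem:universal}, $h\circ\vartheta=h$, and hence $\vartheta$ is the identity. By \S\ref{sec:high} the only fixed points of $f$ are the zeroes of $\omega$. The zeroes are therefore the two vertices, and the poles on the sphere are the images of the centres.

Thus $Y=M'$. The sixth power of a map induced by $\Phi^{\pm1}$ on $Y$ is the map of the word $(R_0R_1R_2)^2$, and Theorem~\ref{thm:main} applies. \qed

\section{Words that do not embed}

We finish the proof of Theorem~\ref{thm:words}. By \S\ref{sec:g3} the surface is $M_3$, and the condition is sufficient by Theorem~\ref{thm:main}. Suppose now that two letters are never neighbours. Shifting the indices by $2$ is a symmetry of $\hat M_3$, so we may assume that these letters are $R_1$ and $R_{-1}=R_2$. After a cyclic permutation the word is
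$$R_{\eta_0}^{\mu_0}R_0^{\nu_0}\cdots R_{\eta_{T-1}}^{\mu_{T-1}}R_0^{\nu_{T-1}},\qquad \eta_t=\pm1,\quad\mu_t,\nu_t\geq1,$$
and both signs occur. Extend these data periodically in $t$. We construct a lift $F$ of $f$ with fixed points in two parallel strips, by minimising an action as in Aubry--Mather theory. A count of indices then transfers the fixed points to the pseudo-Anosov map.

\subsection{Two parallel strips}
Let $\Sigma^-$ be the strip of index $0$ containing $[0,1]e_0+[0,1]e_1$, and let $\Sigma^+=\Sigma^-+e_{-1}-e_1$. These strips are disjoint, and $\tau_2,\tau_3,\tau_4$ fix them pointwise. On both we use the coordinates $y=x_0\in[0,1]$ and $s=s_0$. On $\Sigma^-$, for $k\in\Z$, we have $x_1=k$ when $s\in[2k-1,2k]$, and $x_{-1}=k$ when $s\in[2k,2k+1]$.

Choose integers $z_t$ such that $z_t$ is even exactly when $\eta_t=1$, and such that $z_{t+1}-z_t\in\{0,1\}$. Then $Z=z_{t+T}-z_t$ is an even constant with $2\leq Z\leq T$. Fix one strip $\Sigma^\pm$, and put
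$$w_t=z_t\pm\eta_t,\qquad k_t=\lceil z_t/2\rceil .$$
Let $\rho_t(s)$ be the signed distance from the interval $[w_t,w_t+1]$ to $s$. The description of the strips gives
$$x_{\eta_t}-k_t=\rho_t(s)\qquad\text{on $\Sigma^\pm$, whenever }|\rho_t(s)|\leq1 .$$
The integer $k_t$ is the same for both strips. For $t<t'$ we have $0\le z_{t'}-z_t\le t'-t$, and $z_{t'}>z_t$ if $\eta_{t'}\neq\eta_t$. Hence
\begin{equation}\label{eq:walls}
-1\leq w_{t'}-w_t\leq 2(t'-t)+1 .
\end{equation}

Define $F$ as follows. Lift each letter $R_{\eta_t}$ to $x\mapsto R_{\eta_t}(x)-k_ta_{\eta_t}$, lift $R_0$ as before, and end with the translation by $-\frac Z2a_0$, which lowers $s$ by $Z$. This lift does not depend on the chosen strip. The lift of $R_0^{\nu_t}$ acts by $s\mapsto s+2\nu_ty$. The lift of $R_{\eta_t}^{\mu_t}$ acts by $y\mapsto y+2\mu_t\rho_t(s)$, provided that $|\rho_t(s)|\le 1$ and that the old and new values of $y$ lie in $[0,1]$.

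On real sequences $(r_t)$ with $r_{t+T}=r_t+Z$ consider
$$E(r)=\sum_{t=0}^{T-1}\left(\frac{(r_{t+1}-r_t)^2}{4\nu_t}+\mu_t\,\rho_t(r_t)^2\right).$$
This function is convex, proper and $C^1$. Its critical points are its minima, and they form a nonempty compact set. With $y_t=(r_{t+1}-r_t)/(2\nu_t)$, they are the solutions of
\begin{equation}\label{eq:EL}
y_t=y_{t-1}+2\mu_t\,\rho_t(r_t).
\end{equation}

\begin{Lemma}
Every minimum satisfies $0<y_t<1$ for all $t$.
\end{Lemma}

\begin{proof}
If $y_t$ is constant, its value is $Z/(2\sum_{t=0}^{T-1}\nu_t)\in(0,\frac12]$. Otherwise let $t,\dots,t'-1$ be a maximal run on which $y$ takes its largest value $y_{\max}$, and put $\nu=\nu_t+\dots+\nu_{t'-1}\geq t'-t$. By \eqref{eq:EL}, $r_t>w_t+1$ and $r_{t'}<w_{t'}$. So \eqref{eq:walls} gives
$$2\nu\, y_{\max}=r_{t'}-r_t<w_{t'}-w_t-1\leq2\nu .$$
For a maximal run with the smallest value we get $r_t<w_t$ and $r_{t'}>w_{t'}+1$ in the same way, so $2\nu\,y_{\min}>w_{t'}-w_t+1\geq0$.
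\end{proof}

By \eqref{eq:EL} we also have $|\rho_t(r_t)|<\frac12$. So each minimum gives a fixed point $(y,s)=(y_{-1},r_0)$ of $F$ in the interior of $\Sigma^\pm$. Let $K^\pm$ be the compact set of these points. The inequalities are strict, so any fixed point near $K^\pm$ also solves \eqref{eq:EL}. Thus $K^+$ and $K^-$ are disjoint, nonempty, and open and closed in $\Fix(F)$.

\begin{Remark}
For the word $R_1R_0R_2R_0$ with $z_0=0$, the two fixed points have coordinates $(x_{-1},x_0,x_1)$ equal to $(0,\frac14,\frac14)$ and $(1,\frac34,-\frac14)$.
\end{Remark}

\subsection{Passing to the pseudo-Anosov map}
The set $\Fix(F)$ is compact, since $F-A$ is bounded and $A-I$ is invertible.

\begin{Lemma}
The map $F$ fixes no vertex, and the total index of $\Fix(F)$ is at most $-2$.
\end{Lemma}

\begin{proof}
Suppose that $F$ fixes a vertex. Its orbit stays at bounded distance from the orbit of a point $p\in K^+$. The translates of a square with indices $2,3$ form an itinerary for the vertex. Every square in an itinerary of $p$ has index $0$, since $p^k_0\notin\Z$. So there are no ties, and by Lemma~\ref{lem:monotone} all late steps are translations. Every index occurs, so no index separates at late times, and the squares are cornered. The orbit of $p$ is periodic modulo $L$, so the vector $z$ of Lemma~\ref{lem:corner} takes finitely many values. It evolves by a hyperbolic matrix, so it is zero. This contradicts $p_0\notin\Z$.

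Away from the vertices, $(x_0+x_2+x_4,\ x_1+x_3+x_5)$ is a local coordinate on $\hat M_3$. In this coordinate $F$ is piecewise affine, and its derivatives are products of the shears $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. So $\mathrm{id}-F$ has Jacobian $2-\operatorname{tr}DF\leq0$. Compute the index of an open and closed subset of $\Fix(F)$ as the degree of $\mathrm{id}-F$ at a generic small value. We find that the index is at most $0$. It is at most $-1$ if the Jacobian is negative on open sets arbitrarily close to the subset.

This last condition holds for $K^\pm$. Indeed, if a minimum has every $r_t$ in $(w_t,w_t+1)$, we can add a constant to it until some $r_t$ reaches an endpoint, and it remains a minimum. So some minimum has $r_t\notin(w_t,w_t+1)$ for some $t$. Arbitrarily close to the corresponding fixed point there are open sets of points with $\rho_t\neq0$ at stage $t$. On these sets both shears occur in $DF$, so $\operatorname{tr}DF>2$. Hence $K^+$ and $K^-$ each contribute at most $-1$, and the rest of $\Fix(F)$ contributes at most $0$.
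\end{proof}

By (P), $f$ is isotopic relative to the vertices to the pseudo-Anosov map $\phi$, whose singularities are the vertices. Lift the isotopy starting from $F$, and let $G$ be the resulting lift of $\phi$. The fixed points stay in a compact set during the isotopy, so $\Fix(G)$ has index at most $-2$. Since $G$ fixes no vertex, its fixed points are regular, and each has index at least $-1$. So $G$ has at least two fixed points.

The lifted Franks map of $\phi$ semiconjugates $G$ to an affine map $x\mapsto Ax+m$, which has only one fixed point. Hence it is not injective, and $\phi$ does not embed. This proves Theorem~\ref{thm:words}. \qed

\end{document}
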